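# Deligne's exceptional series is finite, and its relations are complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne conjectured in 1996 that the exceptional Lie algebras belong to a one-parameter family of tensor categories, as the orthogonal and symplectic Lie algebras do. We disprove this: the defining relations are inconsistent outside an explicit finite set of parameters. At each of the five exceptional Lie algebras, we prove that the same relations give a complete presentation of the category of invariant tensors. We also prove the conjecture of Gandhi, Savage and Zainoulline on the 26-dimensional representation of $F_4$. No computer calculation is used.

## 1. Introduction

The Brauer category, and the Brauer web category of Shen, Song and Wang [SSW], describe invariant tensors of types $BCD$ by a few local relations that depend on a free parameter. For the exceptional types there are two corresponding questions. Is there a family with a free parameter? Do the known local relations generate all relations? We answer both.

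Let $\Bbbk$ be an algebraically closed field of characteristic zero. A *tensor category* means an essentially small, $\Bbbk$-linear, additive, idempotent complete, rigid symmetric monoidal category. It need not be abelian, and its morphism spaces, including $\operatorname{End}(\mathbf 1)$, may be infinite dimensional.

Let $d\in\Bbbk\setminus\{-2\}$. A Lie algebra $\mathfrak g$ in a tensor category is *exceptional of dimension $d$* if its Killing form $\kappa$ is nondegenerate and

$$\dim\mathfrak g=d,\qquad \operatorname{tr}(\operatorname{ad}_x^4)=\frac{5}{2(d+2)}\,\kappa(x,x)^2. \tag{1.1}$$

The simple Lie algebras $A_1,A_2,G_2,D_4,F_4,E_6,E_7,E_8$ satisfy (1.1) [Ok].

Let $\mathsf{Exc}(d)$ be the tensor category freely generated by such a Lie algebra. It is the additive idempotent completion of the category of trivalent graphs modulo five relations: antisymmetry, Jacobi, the value of the circle, the value of the bigon, and the polarized quartic identity.

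### Previous results

Following Vogel [V] (see also Cvitanović [Cv]), Deligne [D2] conjectured that there is a semisimple tensor category over $\mathbb Q(t)$ containing an exceptional Lie algebra of nonconstant dimension. The diagrammatic form of the conjecture is studied by Cohen and de Man [CdM2] and by Morrison, Snyder and Thurston [MST].

Uniform decompositions are known through the fourth tensor power [CdM1]. They were recently extended to the fifth, where some constituents specialize to reducible representations [W2]. Thurston [Th] and Westbury [W1] showed by computer that the analogous families for the first two rows of the magic square are finite. For the exceptional series itself, consistency of the relations remained open.

Web presentations are known in rank two [Kup] and in types $A$ [CKM], $C$ [BERT] and $B$ [BER]. For $F_4$, Gandhi, Savage and Zainoulline [GSZ] constructed a full diagrammatic functor and conjectured that it is faithful. Savage and Westbury [SW] constructed a quantum version and asked the same question. To my knowledge, the standard relations were not known even to evaluate all closed diagrams in any of the types $F_4,E_6,E_7,E_8$.

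### New results

**Theorem A.** *If $\mathsf{Exc}(d)\neq0$, then either*
$$d\in\{0,1,3,8,14,28,52,78,133,248\}$$
*or*
$$-d\in\{242,244,245,247,252,258,272,296,322,377,434,492\}.$$

Taking $\Bbbk=\overline{\mathbb Q(t)}$ shows that Deligne's conjecture is false, even if semisimplicity and all finiteness conditions are dropped. The intermediate point $E_{7\frac12}$, with $d=190$, is also excluded.

Every value in the first list occurs; $0$ and $1$ come from the zero algebra and $\mathfrak{osp}(1|2)$. I do not decide whether the twelve negative values occur.

**Theorem B.** *Let $\mathfrak g$ be simple of type $G_2,F_4,E_6,E_7$ or $E_8$. Then $\mathsf{Exc}(\dim\mathfrak g)\to\operatorname{Rep}\operatorname{Aut}(\mathfrak g)$ is an equivalence.*

Thus the five relations imply every identity between invariant tensors of $E_8$, and they evaluate every closed trivalent graph. The statement fails for $D_4$, because $\mathfrak{osp}(10|2)$ satisfies the same relations as $\mathfrak{so}_8$.

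Call an object *metric* if it carries a nondegenerate symmetric bilinear form. Let $\mathsf{Alb}$ be the tensor category generated by a metric object $V$ with a symmetric trilinear form $(xy,z)$, subject to
$$\dim V=26,\qquad \operatorname{tr}(y\mapsto xy)=0,\qquad (x^2,x^2)=(x,x)^2. \tag{1.2}$$
The traceless part of the Albert algebra satisfies (1.2), with the projected Jordan product and $(x,x)=\frac16\operatorname{tr}x^2$.

**Theorem C.** *The functor $\mathsf{Alb}\to\operatorname{Rep}F_4$ is an equivalence. In particular, the faithfulness conjecture of [GSZ] is true.*

Section 7 deduces a version for quantum groups over $\mathbb C[[\hbar]]$. I do not prove the corresponding statement over $\mathbb C(q)$.

### Method

We enlarge the category until $\mathfrak g$ has enough actual elements to carry out classical structure theory. Such base changes go back to Deligne [D1, D3]. We adjoin extremal elements (see [CSUW]) to build subalgebras $A_1\subset A_2\subset A_3\subset D_4$, and then apply Hurwitz's theorem.

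The main difficulty is to show that adjoining these elements does not make the category zero. This is Proposition 4.2. Its linear factors are familiar from the dimension formulas of Landsberg and Manivel [LM]. Those formulas concern actual Lie algebras, so we cannot use them here.

## 2. Extensions of tensor categories

A formula written with variables denotes an identity between morphisms, obtained by full polarization. A sum over dual bases denotes a copairing. A *point* of $X$ is a morphism $\mathbf 1\to X$. An object is *free* if it is isomorphic to some $\mathbf 1^{\oplus r}$.

An *extension* of $\mathcal C$ is a linear symmetric monoidal functor to a **nonzero** tensor category. We use three constructions on a nonzero $\mathcal C$.

1. Extend scalars along a homomorphism from $\operatorname{End}(\mathbf 1)$ to an algebraically closed field. So we may assume that $\operatorname{End}(\mathbf 1)$ is such a field whenever convenient. Summands of free objects are then free.
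2. Pass to $\mathbb Z/2$-graded objects with the Koszul sign rule. This adjoins an odd line $\Pi$.
3. Let $\widehat{\mathcal C}$ be the abelian category of linear presheaves on $\mathcal C$, with Day convolution. For a nonzero commutative algebra $B$ in $\widehat{\mathcal C}$, replace $\operatorname{Hom}(X,Y)$ by $\operatorname{Hom}(X,Y\otimes B)$ and complete under idempotents.

Symmetric algebras, kernels and images are taken in $\widehat{\mathcal C}$. For $X\in\mathcal C$, the functors $X\otimes-$ and $\operatorname{Hom}(X,-)$ are exact and preserve colimits. In particular, $B[s^{-1}]\neq0$ for every non-nilpotent point $s$ of $B$.

**Lemma 2.1.** *Let $A=\bigoplus A_j$ be a graded quotient algebra of $\operatorname{Sym}(P^*)$ with every $A_j\ne0$. In some extension there are points $e$ of $P$ and $z$ of $P^*$ such that $e$ satisfies the equations defining $A$ and $\langle z,e\rangle=1$.*

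*Proof.* Take the tautological points over $A\otimes\operatorname{Sym}(P)$. The element $\langle z,e\rangle^j:\mathbf 1\to A_j\otimes S^jP$ corresponds to the projection $S^jP^*\to A_j$, so it is nonzero. Invert $\langle z,e\rangle$ and rescale $z$. ∎

**Lemma 2.2.** *A nonzero object $Z$ has $\mathbf 1$ or $\Pi$ as a summand in some extension.*

*Proof.* Suppose $S^aZ=0=\Lambda^bZ$. Then every Schur functor of degree $ab$ kills $Z$, so $Z^{\otimes ab}=0$. This is impossible, since $Z$ is a summand of $Z\otimes(Z^*\otimes Z)^{\otimes j}$ for all $j$. Hence Lemma 2.1 applies to the full symmetric algebra, with $P=Z$ or $P=\Pi\otimes Z$. ∎

**Lemma 2.3.** *Let $W$ be metric of dimension $w\in\Bbbk\setminus\{0,-2,-4,\dots\}$. In some faithful extension, $W$ has a point $x$ with $(x,x)=1$.*

*Proof.* Let $q\in\operatorname{Sym}(W^*)$ be the quadratic form and $\Delta$ the Laplacian. In degree $i$ we have $[\Delta,q]=4i+2w$. So for $\phi$ of degree $2j$,
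$$\Delta^{j+1}(q\phi)=(j+1)(4j+2w)\Delta^j\phi.$$
Define a map $\operatorname{Sym}(W^*)\to\mathbf 1$ to be zero in odd degrees and $\Delta^j/\prod_{i=0}^{j-1}(i+1)(4i+2w)$ in degree $2j$. It factors through $B=\operatorname{Sym}(W^*)/(q-1)$ and splits the unit of $B$. Extension by $B$ is therefore faithful. ∎

A *triality* consists of metric objects $W_1,W_2,W_3$ and a morphism $W_1\otimes W_2\otimes W_3\to\mathbf 1$, such that each of the three induced products $W_i\otimes W_j\to W_l$ satisfies
$$(xy,xy)=\lambda_l(x,x)(y,y),\qquad\lambda_l\in\Bbbk^\times.$$
The next lemma is related to Rost's diagrammatic form of Hurwitz's theorem [Ro].

**Lemma 2.4.** *If each $W_i$ in a triality has dimension in $\Bbbk\setminus\{0,-2,-4,\dots\}$, then all three are free in some extension.*

*Proof.* By Lemma 2.3, assume that each $W_i$ has a unit vector. For $x\in W_1$, multiplication by $x$ is a self-adjoint operator $\gamma(x)$ on $W_2\oplus W_3$ that exchanges the summands. Its square is $\lambda_3(x,x)$ on $W_2$ and $\lambda_2(x,x)$ on $W_3$. Taking $x$ to be a unit vector gives $\lambda_2=\lambda_3=:\lambda$.

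Consider any further extension that contains $\Pi$ and in which $\operatorname{End}(\mathbf 1)$ is an algebraically closed field. Let $\overline W_i$ be the super vector space $\operatorname{Hom}(\mathbf 1,W_i)\oplus\operatorname{Hom}(\Pi,W_i)$, with each summand taken modulo the radical of its form. The products descend to these spaces by self-adjointness.

The even parts carry a composition of nondegenerate quadratic forms in which multiplication by a unit vector is bijective. Identifying them by such multiplications gives a unital composition algebra. By Hurwitz's theorem, which needs no finiteness hypothesis [Ka], the even parts have dimension at most $8$.

Suppose $\overline W_1$ has nonzero odd part. Choose odd $x,y$ with $(x,y)=1$. Polarizing $\gamma(x)^2=\lambda(x,x)$, with the Koszul sign, gives
$$\gamma(x)\gamma(y)-\gamma(y)\gamma(x)=2\lambda$$
on $\overline W_2\oplus\overline W_3$. The even part $S$ of this space is nonzero and finite dimensional. So $S+\gamma(x)S+\gamma(y)S$ is a nonzero finite-dimensional module over a Weyl algebra, which is impossible. By symmetry, every $\overline W_i$ is even of dimension at most $8$.

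Choose the extension so that $\sum\dim\overline W_i$ is maximal. Lifting orthonormal bases gives $W_i=\mathbf 1^{\oplus r_i}\perp W_i'$, where $r_i=\dim\overline W_i$. If some $W_i'$ were nonzero, Lemma 2.2 would contradict maximality. ∎

## 3. Extremal elements and frames

Let $\mathfrak g$ be exceptional of dimension $d$ in a nonzero tensor category. Choose $m\in\Bbbk\setminus\{0,1\}$ with
$$d=60(m+m^{-1})-122,$$
and put $h=6m-6$ and $(x,y)=\kappa(x,y)/2h$. The parameter $m$ is determined up to inversion. For $E_8$ one may take $m=6$ and $h=30$.

Write $x$ for $\operatorname{ad}_x$ inside traces. Then $\operatorname{tr}(x^4)=6m(x,x)^2$. Since $\operatorname{ad}_x$ is skew-adjoint,
$$\operatorname{tr}x=0,\qquad \operatorname{tr}(xy)=2h(x,y),\qquad \operatorname{tr}(xyz)=h([x,y],z). \tag{3.1}$$
Moreover,
$$\begin{aligned}\operatorname{tr}(wxyz)={}&2m\big((w,x)(y,z)+(w,y)(x,z)+(w,z)(x,y)\big)\\&+\tfrac h3\big(([w,x],[y,z])-([w,z],[x,y])\big).\end{aligned} \tag{3.2}$$
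Indeed, the difference of the two sides is cyclically symmetric. By (3.1) and Jacobi it is also symmetric in $w,x$. So it is totally symmetric, and it vanishes on the diagonal.

A point $e$ of $\mathfrak g$ is *extremal* if $[e,[e,x]]=-2(e,x)e$, as an identity of morphisms in $x$.

A *frame* is a homomorphism from a simply laced simple Lie algebra $\mathfrak s$ over $\Bbbk$ to $\operatorname{Hom}(\mathbf 1,\mathfrak g)$ with two properties: some root vector is extremal, and the form pulls back to the one for which roots have square length $2$. We identify the Cartan subalgebra $\mathfrak t$ of $\mathfrak s$ with its dual, and write $E_\alpha,H_\alpha,F_\alpha$ for the standard triples.

**Lemma 3.1.** *For a frame $\mathfrak s$, we have $\mathfrak g=\mathfrak s\perp\bigoplus_L L\otimes M_L$, where $L$ runs over the trivial and minuscule $\mathfrak s$-modules. All root vectors are extremal.*

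*Proof.* The form splits off $\mathfrak s$. If $E$ is an extremal root vector, then $U(\mathfrak s)$ acts on $\mathfrak s^\perp$ through $U(\mathfrak s)/(E^2)$. The conjugates of $E$ span $\mathfrak s$ and have square zero in this quotient. So the quotient is finite dimensional by PBW, and hence semisimple. Its simple modules are the trivial and minuscule ones, which gives the decomposition.

For any root vector, both sides of the extremality identity vanish on $\mathfrak s^\perp$. On $\mathfrak s$ the identity is classical. ∎

Thus $\mathfrak g$ is a sum of weight objects $\mathfrak g_\mu$. For a root $\alpha$ we have $\mathfrak g_\alpha=\mathbf 1E_\alpha$. Also $\mathfrak g_0=\mathfrak t\perp\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak s$.

Each root $\alpha$ gives a frame $E,H,F$ of type $A_1$, and hence a decomposition
$$\mathfrak g=\mathfrak{sl}_2\oplus(\Bbbk^2\otimes V_\alpha)\oplus\mathfrak c_\alpha.$$
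Here $V_\alpha$ is the $1$-eigenobject of $H$. On $V_\alpha$ we have $[x,y]=\omega(x,y)E$, where $\omega(x,y)=-(x,[F,y])$ is a nondegenerate, alternating, $\mathfrak c_\alpha$-invariant form. Evaluating $\operatorname{tr}H^2$ and $\operatorname{tr}(H^2ab)$ by (3.1) and (3.2) gives
$$\dim V_\alpha=2h-4,\qquad \operatorname{tr}_{V_\alpha}(ab)=2m(a,b)\quad(a,b\in\mathfrak c_\alpha). \tag{3.3}$$
In particular, $\mathfrak c_\alpha$ is a summand of $V_\alpha\otimes V_\alpha^*$.

**Lemma 3.2.** *For $x\in V_\alpha$ put $x^\sharp=[x,[x,F]]$. Then $x^\sharp\in\mathfrak c_\alpha$, and $(x^\sharp,a)=\omega([a,x],x)$ for $a\in\mathfrak c_\alpha$. For $y\in V_\alpha$ and $y'=[F,y]$,*
$$[x,[x,y']]+2(x,y')x=[x^\sharp,y]. \tag{3.4}$$
*A point $x$ of $V_\alpha$ with $x^\sharp=0$ is extremal.*

*Proof.* For $a$ of $H$-weight zero, invariance gives $(x^\sharp,a)=(F,[x,[x,a]])=\omega([a,x],x)$. This vanishes for $a=H$, so $x^\sharp\in\mathfrak c_\alpha$. The Leibniz rule gives
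$$\operatorname{ad}_x^2[F,y]=[x^\sharp,y]+2\omega(x,y)[[x,F],E]=[x^\sharp,y]+2\omega(x,y)x,$$
which is (3.4). If $x^\sharp=0$, these formulas prove extremality on $H$-weights $-2,-1,0$. On positive weights both sides vanish. ∎

**Lemma 3.3.** *Let $e$ be an extremal point and $z$ a point with $(e,z)=1$.*

*(a) There is a frame of type $A_1$ with $E=e$.*

*(b) Suppose that $e\in\mathfrak g_\mu$ and $z\in\mathfrak g_{-\mu}$ for a given frame $\mathfrak s$, where $(\mathfrak s,\mu)$ is $(A_1,\varpi_1)$, $(A_2,\varpi_1)$ or $(A_3,\varpi_2)$. Then there is a frame of type $A_2$, $A_3$ or $D_4$, respectively.*

*Proof.* (a) We use Morozov's argument in the ordinary Lie algebra of points. Put $t=[e,z]$. Then $[t,e]=2e$, and $w=[t,z]+2z$ lies in $\ker\operatorname{ad}_e$. The identity
$$[\operatorname{ad}_e^j,\operatorname{ad}_z]=j(\operatorname{ad}_t-j+1)\operatorname{ad}_e^{j-1}$$
shows that $\operatorname{ad}_t-j+1$ maps $\ker\operatorname{ad}_e\cap\operatorname{im}\operatorname{ad}_e^{j-1}$ into $\ker\operatorname{ad}_e\cap\operatorname{im}\operatorname{ad}_e^j$. Since $\operatorname{ad}_e^3=0$, the operator $\operatorname{ad}_t+2$ is invertible on $\ker\operatorname{ad}_e$.

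Put $f=z-(\operatorname{ad}_t+2)^{-1}w$. Then $(e,t,f)$ is an $\mathfrak{sl}_2$-triple, and $2(e,f)=(t,t)=2(e,z)=2$.

(b) The point $f$ has weight $-\mu$ and is extremal by Lemma 3.1. Add $E_0=f$, $F_0=e$, $H_0=-t$ to the Chevalley generators of $\mathfrak s$. Write $\mu=\varpi_j$. We check Serre's relations for the diagram with a new node attached to $j$.

Since $e$ and $f$ are highest and lowest vectors of minuscule modules, the relations in which the old generators act on $E_0,F_0$ hold. Since $H_0\in\mathfrak g_0$, it commutes with $\mathfrak t$ and acts on the line $\mathfrak g_{\pm\alpha_i}$ by $\pm(H_0,H_i)=\mp\delta_{ij}$. Extremality gives $\operatorname{ad}_{E_0}^2E_j=\operatorname{ad}_{F_0}^2F_j=0$. Serre's theorem now gives the frame. ∎

## 4. Existence of extremal elements

We treat three cases together. In each, put
$$P=\mathfrak g_\mu,\qquad P'=\mathfrak g_{-\mu}\cong P^*,\qquad\mathfrak l=\mathfrak g_0,$$
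and define $\beta$ and $c_1$ by the table.

| Case | Frame | $\mu$ | $\beta$ | $c_1$ |
|---|---|---|---|---|
| I | none, so $P=P'=\mathfrak l=\mathfrak g$ | $0$ | $2m$ | $2h$ |
| II | $A_1$ | $\varpi_1$ | $2m-2$ | $h-1$ |
| III | $A_2$ | $\varpi_1=\varepsilon_1$ | $2m-4$ | $4m-6$ |

Let $\Omega=\sum a_i\otimes a^i$ and $C=\sum a_ia^i$ be the split Casimir and the Casimir of $\mathfrak l$. For $x\in P$ and $y'\in P'$,
$$(\Omega(x\otimes x),y'\otimes y')=([x,y'],[x,y']). \tag{4.1}$$
In case I, we also have $(\Omega^2(x\otimes x),y\otimes y)=\operatorname{tr}(x^2y^2)$. So (3.2) gives
$$(\Omega+2m)(\Omega-2)(x\otimes x)=2m(x,x)\sum a_i\otimes a^i. \tag{4.2}$$

In case II, $P=V_\alpha$ for the positive root $\alpha$. The trace of $a\in\mathfrak c$ on $P$ vanishes because $a$ preserves $\omega$.

In case III, take $\alpha=\varepsilon_1-\varepsilon_3$. Then
$$V_\alpha=\mathfrak g_{\varepsilon_1-\varepsilon_2}\oplus P\oplus\mathfrak g_{-\varepsilon_3}\oplus\mathfrak g_{\varepsilon_2-\varepsilon_3}. \tag{4.3}$$
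As a $\mathfrak c$-module this is $\mathbf 1\oplus P\oplus P^*\oplus\mathbf 1$. For $a,b\in\mathfrak c$ we obtain
$$\dim P=h-3,\qquad\operatorname{tr}_P(ab)=m(a,b),\qquad\operatorname{tr}_P(a)=0. \tag{4.4}$$
The first two equalities follow from (3.3). For the last, (3.2) gives $0=\operatorname{tr}(H^3a)=2\sum_i\varepsilon_i(H)^3\operatorname{tr}_P(a)$ for all $H\in\mathfrak t$.

**Lemma 4.1.** *In all cases $C$ acts on $P$ and $P'$ by $c_1$. In cases II and III, let $T=\mathfrak c_\alpha\cap\mathfrak g_{2\mu-\alpha}$ and regard $\sharp$ as a morphism $S^2P\to T$. There is a morphism $\iota:T\to S^2P$ with*
$$\iota\sharp=\Omega-2,\qquad\sharp\iota=-(\beta+2)\ne0.$$
*In particular, in these two cases $(\Omega+\beta)(\Omega-2)=0$ on $S^2P$ and on $S^2P'$.*

*Proof.* Case I is immediate, so assume case II or III. Let $x_i,x^i$ be dual bases of $P,P'$. For $x\in P$, invariance and Jacobi give
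$$Cx=\sum[[x,x^i],x_i]=\Big[\sum[x_i,x^i],x\Big]+\sum[[x,x_i],x^i].$$
The element $\sum[x_i,x^i]$ is dual to $\operatorname{tr}_P$, so it equals $(\dim P)\mu$. The last sum is $[E,[F,x]]=x$ in case II, and zero in case III. Since $(\mu,\mu)$ is $\frac12$ and $\frac23$ respectively, we obtain $c_1$. The statement for $P'$ follows by duality.

Put $y^i=[E,x^i]$ and $\iota(a)=-\sum x_i\otimes[a,y^i]$. This tensor is symmetric. For $y'=[F,y]\in P'$ it satisfies $(\iota(a),y'\otimes y')=\omega([a,y],y)$. By (4.1) and (3.4),
$$((\Omega-2)(x\otimes x),y'\otimes y')=\omega([x^\sharp,y],y).$$
Hence $\iota\sharp=\Omega-2$. For $b\in\mathfrak c_\alpha\cap\mathfrak g_{\alpha-2\mu}$,
$$(\sharp\iota(a),b)=-\sum\omega([b,x_i],[a,y^i])=-\operatorname{tr}_P(ab).$$
In case II this is $-2m(a,b)$, by (3.3).

In case III, $b$ maps each summand of (4.3) to the next, and $a$ maps each to the previous one. The element $[a,b]$ acts on a root line $\mathfrak g_\gamma$ by $-(\gamma,\varepsilon_2)(a,b)$. Using cyclicity for the third summand, the traces of $ab$ on the four summands are $(a,b)$, $\operatorname{tr}_P(ab)$, $(a,b)$ and $0$. So (3.3) gives $\operatorname{tr}_P(ab)=(2m-2)(a,b)$. ∎

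Define
$$R=(\Omega-2)S^2P',\qquad A=\operatorname{Sym}(P')/(R).$$
Let $e\in P\otimes A_1$ be the tautological point. It is $\mathfrak l$-invariant, and it is extremal over $A$. In case I, this is because (4.1) says that the self-adjoint operator $\operatorname{ad}_e^2+2(e,\cdot)e$ has zero quadratic form. In cases II and III, Lemma 4.1 gives $e^\sharp=0$, and Lemma 3.2 applies.

**Proposition 4.2.** *Suppose $n\ge1$, $A_n\ne0$ and $A_{n+1}=0$. Then:*

- *in case I, $(n+6m-7)(2n+6m-5)(n+4m-4)(n+5m-6)=0$;*
- *in case II, $(n+4m-6)(n+3m-4)(n+2m-2)=0$;*
- *in case III, $(n+3m-6)(n+2m-3)=0$.*

*Proof.* Let $Q=P'\otimes A$, graded by degree in $A$, and let $X$ be the action of $\Omega$ on these two tensor factors. We will find a polynomial identity for $X$ on $Q_n$ and take its partial trace over $P'$, written $\operatorname{ptr}$. This does not require $A_n$ to be dualizable.

On the quotient $A_j$ of $P'^{\otimes j}$, the operator $\Omega$ on any two factors becomes $2$. So $C$ acts on $A_j$ by
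$$c_j=jc_1+2j(j-1).$$
It acts on $Q_j$ by $c_1+2X+c_j$. Therefore $X$ preserves every $\mathfrak l$-stable subobject of $Q_j$.

Write $\ell_z=(z,e)\in A_1$ for $z\in P'$. We have $X=0$ on $Q_0$, and the Leibniz rule gives
$$X(\ell_zv)=\ell_zXv+[[z,e],v]\qquad(v\in Q). \tag{4.5}$$
In particular, $R\subset Q_1$ is spanned by the expressions
$$r(z)=-(X-2)(\ell_zz)=[z,[z,e]]+2\ell_zz.$$
Extremality gives $[e,r(z)]=2\ell_z[z,e]+2\ell_z[e,z]=0$.

**Step 1: a filtration.** Define $\mathfrak l$-stable graded $A$-submodules of $Q$ by
$$N=\ker\big(v\mapsto(v,e)\big),\qquad I=[e,\mathfrak g_{-2\mu}\otimes A],\qquad M=I+AR,$$
except that in case I we take $I=[e,Q]+Ae$. We claim that
$$(X-j+1)N_j\subset M,\qquad(X+\beta)M\subset I. \tag{4.6}$$

By exactness of the Koszul complex of $\operatorname{Sym}(P')$, the module $N$ is generated by $N_1=\Lambda^2P'\oplus R$. For $z,v\in P'$,
$$X(\ell_zv-\ell_vz)=[[z,e],v]-[[v,e],z]=[[z,v],e]\in I.$$
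Since also $XR\subset R$, the first claim holds for $j=1$. Combining the last display with the polarization of $r$ gives
$$[[z,e],v]\equiv\ell_zv+(v,e)z\pmod M.$$
By $A$-linearity this holds for all $v\in Q$. For $v\in N$ the last term vanishes, so (4.5) proves the first claim by induction.

For the second claim, (4.2) and Lemma 4.1 give $(X+\beta)R\subset I$. If $v\in AR$, then $[e,v]=0$, so $[[z,e],v]=[[z,v],e]\in I$. Induction using (4.5) completes the proof of (4.6).

Since $A_{n+1}=0$, we have $N_n=Q_n$. Hence
$$(X+\beta)(X-n+1)Q_n\subset I_n. \tag{4.7}$$

We will also use a general identity. If a metric Lie algebra has Killing form $2h'(\cdot,\cdot)$, then on any module
$$\sum([a_i,a_j],x)\,a^ia^j=\tfrac12\sum[a^i,[x,a_i]]=-h'x. \tag{4.8}$$

**Step 2: case III.** Here $I=0$. On $Q_n$ write $X=\frac{2n}3+Y$, where $Y$ is the split Casimir of $\mathfrak c$. The Casimir of $\mathfrak c$ acts on $A_n$ by
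$$c'=c_n-\tfrac23n^2=\tfrac{4n}3(n+3m-6).$$
By (4.4), the partial traces of $1,Y,Y^2$ are $6m-9,\ 0,\ mc'$. So (4.7) shows that the scalar
$$(6m-9)\big(1-\tfrac n3\big)\big(\tfrac{2n}3+2m-4\big)+mc'=2(n+3m-6)(n+2m-3)$$
kills $A_n$. It must therefore vanish.

**Step 3: case II.** Here $I_n$ is an $\mathfrak l$-equivariant quotient of $F\otimes A_{n-1}$, on which $C$ acts by $2+2(n-1)+c_{n-1}$. Comparing with $c_1+2X+c_n$ gives $X=3-n-h$ on $I_n$. Thus
$$(X+n+h-3)(X+2m-2)(X-n+1)=0\quad\text{on }Q_n.$$
Write $X=\frac n2+Y$ as before, and put $s=\frac32(n+4m-6)$. The Casimir of $\mathfrak c$ acts on $A_n$ by $c'=c_n-\frac12n^2=ns$.

By (3.3), the Killing form of $\mathfrak c$ is $2(4m-6)(\cdot,\cdot)$. By (3.3) and self-duality, $\operatorname{tr}_{P'}(xyz)=m([x,y],z)$ for $x,y,z\in\mathfrak c$. Using (4.8), the partial traces of $1,Y,Y^2,Y^3$ are
$$12m-16,\qquad0,\qquad2mc',\qquad-m(4m-6)c'.$$
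The cubic equals $(Y+s)(Y+\frac n2+2m-2)(Y+1-\frac n2)$. Its partial trace is
$$s\big((3m-4)(2-n)(n+4m-4)+mn(3n+12m-14)\big)=4s(n+3m-4)(n+2m-2).$$
This proves case II.

**Step 4: case I.** Put $u=n+h-1$ and $c=c_n=2nu$. If $u=0$, the conclusion holds. So assume $c\ne0$.

Since $e$ is invariant, $Xe=-2he$. Since $[[z,e],e]=-2\ell_ze$, formula (4.5) gives $X=-2u$ on $A_{n-1}e$.

The map $\operatorname{ad}_e:Q_{n-1}\to Q_n$ commutes with $C$, so
$$X\operatorname{ad}_e=\operatorname{ad}_e(X-h-2n+2).$$
Also $[e,M]\subset Ae$. Hence (4.6) gives $(X+n+h)[e,N_{n-1}]\subset Ae$.

Let $\rho:Q_n\to A_n$ be the action of $\mathfrak g$. Define $\delta:A_n\to Q_n$ by $\delta(\phi)=\sum a_i\otimes a^i\phi$. Both maps are equivariant, and
$$X\delta=-h\delta,\qquad\rho X=-h\rho,\qquad\rho\delta=\operatorname{ptr}(\delta\rho)=c.$$
The expressions $\ell_z^{n-1}z$ span $Q_{n-1}$ modulo $N_{n-1}$, and $\delta(\ell_z^n)=-n[e,\ell_z^{n-1}z]$. Therefore
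$$I_n\subset\delta(A_n)+[e,N_{n-1}]+A_{n-1}e.$$
Together with (4.7), these facts show that
$$f(X)=(X+2u)(X+n+h)(X+2m)(X-n+1)$$
maps $Q_n$ into $\delta(A_n)$. It follows that $f(X)=c^{-1}\delta\rho f(X)=c^{-1}f(-h)\delta\rho$, and so
$$\operatorname{ptr}f(X)=f(-h). \tag{4.9}$$

By (3.1), (3.2) and (4.8), the partial traces of $1,X,X^2,X^3,X^4$ are
$$d,\qquad0,\qquad2hc,\qquad-h^2c,\qquad2m(3c^2-hc)+\tfrac23h^3c.$$
For the last of these, the five tensors in (3.2) contribute $c^2$, $c^2-hc$, $c^2$, $h^2c$ and $-h^2c$, before their coefficients are applied.

Write $f=(X+2u)G$, where $G=\big((X+1)(X+h)-\frac c2\big)(X+2m)$. Using $2m=\frac h3+2$ and $md=\frac13(h+1)(5h-6)$, we get
$$\operatorname{ptr}G=\big(\tfrac{19h}3+2\big)c+2hmd,\qquad\operatorname{ptr}(XG)=6c^2+h\big(\tfrac{10h}3+2\big)c,$$
and $f(-h)=(2u-h)(\frac h3-1)c$. Substituting $c=2nu$ gives
$$\begin{aligned}\operatorname{ptr}f(X)-f(-h)&=2u\Big(12n^3+(24h-6)n^2+\big(\tfrac{47}3h^2-5h-6\big)n+\tfrac{2h}3(h+1)(5h-6)\Big)\\&=12u(2n+h+1)\big(n+\tfrac{2h}3\big)\big(n+\tfrac{5h}6-1\big).\end{aligned}$$
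This vanishes by (4.9). Since $h=6m-6$, case I follows. ∎

## 5. Proof of Theorem A

Call $m$ *admissible* if one of the following holds:

- none of $4m,5m,6m$ is an integer;
- $m$ is rational, $m>1$, and $m\notin\{\frac65,\frac54,\frac43,\frac32,2\}$.

**Proposition 5.1.** *If $m$ is admissible, then $\mathfrak g$ is free in some extension.*

*Proof.* It suffices to find a frame for which $\mathfrak g_\mu$ is free for all $\mu\neq0$. Then $V_\alpha$ is free. So is the summand $\mathfrak c_\alpha$ of $V_\alpha\otimes V_\alpha^*$, once $\operatorname{End}(\mathbf 1)$ is a field.

**Step 1: reaching $A_3$.** In cases I, II and III, the dimension of $P$ is $2(5m-6)(6m-5)/m$, $12m-16$ and $6m-9$ respectively. Admissibility therefore gives $A_1\ne0$. Proposition 4.2 then shows that every $A_j$ is nonzero, with one possible exception: case III with $m=\frac53$ and $A_2=0$. Apart from this exception, Lemmas 2.1 and 3.3 successively produce frames of types $A_1$, $A_2$ and $A_3$.

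Consider the exception. By Lemma 4.1, $\Omega=\frac23$ on $S^2P$, and $\sharp:S^2P\to\mathfrak g_{-\varepsilon_2}$ is an isomorphism. Since $[P,P]=0$, the expression $[[x,z],y]$ is symmetric in $x,y\in P$. It is the contraction of $\Omega(x\otimes y)$ with $z\in P'$, so
$$[[x,z],y]=\tfrac13\big((x,z)y+(y,z)x\big).$$
Since $\dim P=1$, every $S^jP$ has dimension $1$ and is nonzero. By Lemma 2.1, we may choose points with $(x,z)=1$ and write $P=\mathbf 1x\oplus Z$, where $Z=\ker(\cdot,z)$.

The element $[x,z]-\mu\in\mathfrak c$ acts by $0$ on $x$ and by $-\frac13$ on $Z$. So it acts by $-\frac13$ on the summand $xZ\cong Z$ of $S^2P$. On the $\mathfrak c$-module $\mathfrak g_{-\varepsilon_2}\cong P^*$, its only eigenvalues are $0$ and $\frac13$. Hence $Z=0$. All $\mathfrak g_\nu$ with $\nu\neq0$ are now free, and we are done in this case.

**Step 2: frames of type $D_r$, for $r=3,4$.** Use orthonormal coordinates $\eta_i$, with roots $\pm\eta_i\pm\eta_j$. The element $H=\eta_1$ has eigenvalues among $0,\pm\frac12,\pm1$. Hence
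$$12m+12=\operatorname{tr}(4H^4-H^2)=6\big(2(r-1)+\dim\mathfrak g_{\eta_1}\big),$$
and so
$$\dim\mathfrak g_{\eta_1}=2m+4-2r. \tag{5.1}$$

For a weight $\mu$ of length one, write $2\mu=\alpha+\alpha'$ as a sum of two roots. Define a quadratic form on $\mathfrak g_\mu$ by
$$q_\mu(x)=([x,[x,F_\alpha]],F_{\alpha'})=(x,[F_\alpha,[F_{\alpha'},x]]).$$
We have $\mathfrak g_{\pm\mu}=L_{\pm\mu}\otimes M_L$, and $F_\alpha F_{\alpha'}$ is an isomorphism between the lines $L_\mu$ and $L_{-\mu}$. So $q_\mu$ is nondegenerate and, up to a factor in $\Bbbk^\times$, independent of choices. The induced identification of $\mathfrak g_\mu$ with $\mathfrak g_{-\mu}$ matches $q_\mu$ with a nonzero multiple of $q_{-\mu}$.

**Step 3: reaching $D_4$.** Take the frame $A_3=D_3$ and the weight $\mu=\eta_1=\varpi_2$. By (5.1), $\dim\mathfrak g_\mu=2m-2$. Admissibility lets us apply Lemma 2.3 twice to get orthonormal points $x_1,x_2$.

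Put $e=x_1+\sqrt{-1}\,x_2$. Then $e^\sharp=q_\mu(e)E_{\alpha'}=0$, so $e$ is extremal. It pairs to $1$ with a point of $\mathfrak g_{-\mu}$. Lemma 3.3 gives a frame of type $D_4$.

**Step 4: triality.** Put
$$\mu_1=\tfrac12(\eta_1+\eta_2+\eta_3+\eta_4),\qquad\mu_2=\tfrac12(\eta_1-\eta_2-\eta_3-\eta_4),\qquad\mu_3=-\eta_1.$$
These weights sum to zero, represent the three minuscule orbits, and are permuted by automorphisms of the root system. So each $W_i=\mathfrak g_{\mu_i}$ has dimension $2m-4$. We claim that the forms $q_{\mu_i}$ and $([x,y],z)$ define a triality.

Let $x\in W_1$, $y\in W_2$, $\alpha=\eta_1+\eta_2$ and $\alpha'=\eta_1-\eta_2$. By weights, $[y,[y,x]]=0$ and $[y,F_\alpha]=0$. The first equality gives $2\operatorname{ad}_{[x,y]}^2=[\operatorname{ad}_y,[\operatorname{ad}_y,\operatorname{ad}_x^2]]$. The second then gives
$$2q_{\eta_1}([x,y])=(\operatorname{ad}_x^2F_\alpha,\operatorname{ad}_y^2F_{\alpha'}).$$
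The two entries on the right lie in the opposite root lines $\mathfrak g_{\pm(\eta_3+\eta_4)}$. Their coefficients are nonzero multiples of $q_{\mu_1}(x)$ and $q_{\mu_2}(y)$. This proves one composition law, and the other two follow by symmetry.

Lemma 2.4 makes the $W_i$ free, and hence all $\mathfrak g_\mu$ with $\mu\ne0$. ∎

Over an algebraically closed field, a nonzero ordinary Lie algebra satisfying (1.1) is semisimple. It is simple, because otherwise $\kappa(x,x)^2$ would have cross terms. For the classical algebras, $\operatorname{tr}\operatorname{ad}_x^4$ is
$$2N\operatorname{tr}x^4+6(\operatorname{tr}x^2)^2\ \text{ on }\mathfrak{sl}_N,\qquad(N\mp8)\operatorname{tr}x^4+3(\operatorname{tr}x^2)^2\ \text{ on }\mathfrak{so}_N,\ \mathfrak{sp}_N.$$
So the algebra is one of the eight listed after (1.1), and it is determined by its dimension.

*Proof of Theorem A.* If $m$ or $m^{-1}$ is admissible, Proposition 5.1 produces an ordinary Lie algebra of dimension $d$ satisfying (1.1). So $d$ is in the first list.

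Otherwise $m$ is rational, and we may assume $|m|\ge1$. If $m>0$, then $m\in\{\frac65,\frac54,\frac43,\frac32,2\}$, which gives $d=0,1,3,8,28$. If $m<0$, then both $m$ and $m^{-1}$ have denominator at most $6$, so
$$-m\in\{1,\tfrac65,\tfrac54,\tfrac43,\tfrac32,\tfrac53,2,\tfrac52,3,4,5,6\}.$$
These values give the second list. ∎

## 6. Completeness of the relations

The extensions used so far need not be faithful. The following criterion shows that this does not matter.

**Proposition 6.1.** *Let $\mathcal D$ be a tensor category presented by a metric object $W$, a trilinear form on $W$, and relations that include $\dim W=d\in\mathbb Z_{>0}$. Let $W_0$ be a model in vector spaces, with automorphism group $G$. Assume:*

*(a) Every extension of $\mathcal D$ has a further extension in which $W$ is free.*

*(b) Every model on a free module over a commutative $\Bbbk$-algebra $S$ becomes isomorphic to $W_0\otimes S'$ over some faithfully flat $S$-algebra $S'$.*

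*Then $\mathcal D\to\operatorname{Rep}G$ is an equivalence.*

*Proof. Faithfulness.* Suppose $Z=\Lambda^{d+1}W$ is nonzero in $\mathcal D$. By Lemma 2.2, it has an invertible summand in some extension. It then stays nonzero in every further extension. But (a) gives a further extension in which $W\cong\mathbf 1^{\oplus d}$, and there $Z=0$. Hence $Z=0$ already in $\mathcal D$.

Applying Lemma 2.3 $d$ times gives a faithful extension in which $W=\mathbf 1^{\oplus d}\perp W'$. Since $W'$ is a summand of $Z$, it vanishes. So $W$ is now a model on $S^d$, where $S=\operatorname{End}(\mathbf 1)$.

A linear combination of diagrams that vanishes on $W_0$ vanishes on $W_0\otimes S'$. By (b), it vanishes on $S^d$. By faithfulness of the extension, it vanishes in $\mathcal D$.

*Fullness.* By (b) and the Nullstellensatz, the trilinear forms on the quadratic space $W_0$ that satisfy the relations form a single $O(W_0)$-orbit. This orbit is closed, so $G$ is reductive by Matsushima's criterion.

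A $G$-invariant tensor in $W_0^{\otimes j}$ defines an equivariant regular map from the orbit to $W_0^{\otimes j}$. Since $O(W_0)$ is reductive, this extends to an equivariant polynomial map on the space of all trilinear forms. By the first fundamental theorem for the orthogonal group, that map is a linear combination of diagrams.

*Essential surjectivity.* The representation $W_0$ is faithful and self-dual, so every simple $G$-module is a summand of one of its tensor powers. ∎

### Proof of Theorem B

The five algebras have $m=\frac53,\frac52,3,4,6$, all of which are admissible. So (a) is Proposition 5.1.

For (b), let $L$ be a model over $S$. The scheme $\operatorname{Isom}(\mathfrak g\otimes S,L)$ of Lie algebra isomorphisms is affine and finitely presented over $S$. It surjects onto $\operatorname{Spec}S$ by the classification in Section 5.

The obstruction to lifting an isomorphism across a square-zero ideal $J$ lies in $H^2(\mathfrak g,\mathfrak g)\otimes J$, which vanishes by Whitehead's lemma. So the scheme is smooth, and hence faithfully flat. Isomorphisms preserve Killing forms, which proves (b). ∎

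### Proof of Theorem C

Polarizing (1.2) gives
$$x(yz)+y(xz)+z(xy)=(y,z)x+(x,z)y+(x,y)z. \tag{6.1}$$
Put $q=(x,x)$ and $t=(x,x^2)$. Then $xx^2=qx$ and $x^2x^2=2tx-qx^2$. The Gram determinant of $x,x^2$ is $D=q^3-t^2$.

*Condition (a).* In $\operatorname{Sym}(V^*)$ we have
$$\Delta q=52,\quad\Delta t=0,\quad(\nabla q,\nabla q)=4q,\quad(\nabla q,\nabla t)=6t,\quad(\nabla t,\nabla t)=9q^2.$$
So $\Delta^{6j}D^{2j}$ is a rational number that does not depend on the model. In the Euclidean real Albert algebra, it is a positive multiple of the spherical mean of $D^{2j}$, so it is positive. Thus $D$ is not nilpotent in any nonzero tensor category. After extension, we may assume that $\operatorname{End}(\mathbf 1)$ is an algebraically closed field and that there is a point $x$ with $D(x)\ne0$.

The span $U$ of $x,x^2$ is a nondegenerate subalgebra whose structure constants depend only on $q$ and $t$. Compare it with the subalgebra generated by a traceless diagonal matrix with the same $q,t$. This shows that $U$ is spanned by points $u_1,u_2,u_3$ with
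$$u_1+u_2+u_3=0,\qquad u_i^2=u_i,\qquad(u_i,u_i)=1.$$
By (6.1), multiplication $L_i$ by $u_i$ satisfies $2L_i^2+L_i=1$ on $U^\perp$. The three operators $(1-2L_i)/3$ are therefore self-adjoint idempotents with sum $1$, and so are mutually orthogonal. Let $W_i$ be their images.

Each $L_i$ has trace zero on $V$ and on $U$, so $\dim W_i=8$. An element $u\in U$ acts on $W_i$ by $-(u_i,u)$.

Take $z\in U$ in (6.1) and compare eigenvalues. For $x\in W_i$, $y\in W_j$ and $\{i,j,l\}=\{1,2,3\}$, we get
$$xy\in W_l,\qquad x^2=-(x,x)u_i.$$
Equation (6.1) also gives $2(xy,xy)+(x^2,y^2)=(x,x)(y,y)$. Since $(u_i,u_j)=-\frac12$,
$$(xy,xy)=\tfrac34(x,x)(y,y).$$
So the $W_i$ form a triality, and Lemma 2.4 proves (a).

*Condition (b).* Given a model over $S$, make $J=S\cdot1\oplus V$ a unital algebra by $x\circ y=xy+2(x,y)1$. By (6.1),
$$x(x^2y)-x^2(xy)=2(x,y)x^2-2(x^2,y)x.$$
This is exactly the Jordan identity for $J$.

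Over an algebraically closed field, the trace form of $J$ is nondegenerate by (1.2), so $J$ is semisimple. The construction above gives three primitive idempotents $(1+u_i)/3$ with sum $1$, whose off-diagonal Peirce spaces $W_i$ have dimension $8$. By the classification of semisimple Jordan algebras [J], $J$ is the Albert algebra.

The second Jordan cohomology of a semisimple Jordan algebra vanishes in characteristic zero. This is the Wedderburn principal theorem of Albert and Penico [J]. The argument with the isomorphism scheme therefore proves (b), exactly as for Theorem B. The automorphism group is $F_4$, so $\mathsf{Alb}\simeq\operatorname{Rep}F_4$.

Finally, after rescaling, the category of [GSZ] with $\delta=26$ has the same generators as $\mathsf{Alb}$, and its relations include (1.2). Its functor to $\operatorname{Rep}F_4$ is therefore faithful. Its square and pentagon relations are redundant. ∎

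## 7. A consequence for quantum groups

Let $W$ be the adjoint representation of $G_2,F_4,E_7$ or $E_8$, or the 26-dimensional representation of $F_4$. Let $\mathcal T$ be the $\mathbb C[[\hbar]]$-linear category of tangled trivalent ribbon graphs. Consider the Reshetikhin–Turaev functor from $\mathcal T$ to $U_\hbar(\mathfrak g)$-modules that sends a strand to the deformation of $W$.

**Corollary D.** *This functor is full. Its kernel is the $\hbar$-adic closure of a tensor ideal generated by finitely many skein relations, each with at most four endpoints.*

*Proof.* The morphism spaces between tensor powers of the deformed module are free of finite rank, and reduce modulo $\hbar$ to the classical ones. Theorems B and C and Nakayama's lemma give fullness. Freeness then shows that the kernel $\mathcal K$ reduces to the classical kernel in $\mathcal T/\hbar\mathcal T$, and that $\mathcal K\cap\hbar\mathcal T=\hbar\mathcal K$.

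By Theorems B and C, the classical kernel is generated by crossing change, untwisting, the symmetry or antisymmetry of the vertex, and the defining relations. Each has at most four endpoints. Lift them to $\mathcal K$, and let $\mathcal K_4$ be the ideal generated by the lifts.

Then $\mathcal K=\mathcal K_4+\hbar\mathcal K$, so $\mathcal K\subset\mathcal K_4+\hbar^j\mathcal T$ for every $j$. Conversely, $\mathcal K$ is closed because the target is $\hbar$-adically separated. ∎
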